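\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\B}{\mathbf{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\Div}{\operatorname{Div}}

\title[Elementary theories of free Burnside groups]
{Undecidability of elementary theories of free Burnside groups of even exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{free Burnside groups, Tarski's problem, elementary theory, undecidability, centralizers, locally finite subgroups, geometric small cancellation.}
\subjclass[2020]{Primary 20F50, 03D35; Secondary 20F65, 20F67, 03C60.}

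\begin{abstract}
Let $B(m,n)$ be the free Burnside group of rank $m\geqslant 2$, where the exponent $n$ is sufficiently large and divisible by $2^9$. We prove that the elementary theory of $B(m,n)$ is undecidable, so that Tarski's decidability problem has a negative answer for these groups. More precisely, this theory is many-one equivalent to true arithmetic, and already its $\exists\forall\exists$-fragment is undecidable. The main algebraic result is that the finite $2$-subgroups of $B(m,n)$ are exactly the centralizers of triples $x,y,z$ with $[x^2,y^2]\neq 1$.
\end{abstract}

\maketitle

\section{Introduction}

Around 1945, Tarski asked whether the elementary theory of a non-abelian free group is decidable. An affirmative answer was given by Kharlampovich and Myasnikov~\cite{KM}; for the structure of this theory see also the work of Sela~\cite{Sela6,Sela8}. The same question can be asked about the free groups of any variety. For non-abelian free nilpotent and free solvable groups the answer is negative by theorems of Mal'cev~\cite{Mal1,Mal2}.

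Here we consider the free Burnside groups (see Definition~\ref{def_main}). For large exponents they are infinite, by Novikov and Adian~\cite{NA} in the odd case and by Ivanov~\cite{Ivanov} and Lysenok~\cite{Lysenok} in the even case. For the exponents treated in~\cite{Adian,Ivanov}, their word and conjugacy problems are solvable. Much less is known about their first-order properties. Coulon and Sela~\cite{CS} took a first step by studying systems of equations, with the exponent odd and large compared with the system. Zamyatin~\cite{Zam} proved that the set of sentences true in \emph{all} groups of a non-abelian variety is undecidable, but this does not decide the question for the free groups of the variety. As far as we know, Tarski's question has been open for every infinite finitely generated free Burnside group. We answer it for all sufficiently large exponents divisible by $2^9$.

\begin{definition}\label{def_main}
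The {\it free Burnside group} $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$-th powers. The rank $m$ is finite; for countably infinite rank we write $B(\infty,n)$. An exponent $n$ is called {\it admissible} if $2^9$ divides $n$ and $n\geqslant n_0$, where $n_0$ is the absolute constant chosen in subsection~\ref{sub_choice}.

The {\it elementary theory} $\Th(G)$ of a group $G$ is the set of first-order sentences in the language $\{\cdot,{}^{-1},1\}$ that hold in $G$. No further constants are allowed.
\end{definition}

We write $C(Z)$ for the centralizer of a subset $Z$ of $B(m,n)$. Ivanov and Ol'shanskii~\cite{IO} proved that the centralizer of a finite $2$-subgroup $F$ is always large: it contains a copy of $B(\infty,n)$. Our first theorem says that $F$ can be recovered from this centralizer, and even from three of its elements.

\medskip

\noindent
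{\bf Theorem A.}
{\it Let $m\geqslant 2$ and let $n$ be admissible.
\begin{enumerate}
\item[{\rm (a)}] If $F$ is a finite $2$-subgroup of $B(m,n)$ and $\omega\in B(m,n)\setminus F$, then $C(F)\cap C(\omega)$ has infinite index in $C(F)$. In particular, $C(C(F))=F$.
\item[{\rm (b)}] A subgroup of $B(m,n)$ is a finite $2$-group if and only if it equals $C(x,y,z)$ for some $x,y,z\in B(m,n)$ with $[x^2,y^2]\neq 1$.
\end{enumerate}
}

\medskip

By statement (b), first-order formulas can quantify over all finite $2$-subgroups of $B(m,n)$. This leads to our main result. Recall that {\it true arithmetic} is the elementary theory of $\langle\N;+,\cdot\rangle$. Two sets of sentences are {\it many-one equivalent} if each is the preimage of the other under a computable map.

\medskip

\noindent
{\bf Theorem B.}
{\it Let $m\geqslant 2$ and let $n$ be admissible. Then $\Th(B(m,n))$ is many-one equivalent to true arithmetic. In particular, it is undecidable and has no recursively enumerable set of axioms.}

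\medskip

Undecidability appears after two alternations of quantifiers. To show this we use the theorem of Slobodskoi~\cite{Slob} that the universal theory of finite groups is undecidable. An {\it $\exists\forall\exists$-sentence} is a sentence of the form $\exists\bar x\,\forall\bar y\,\exists\bar z\,\varphi$ with $\varphi$ quantifier-free.

\medskip

\noindent
{\bf Corollary C.}
{\it Let $m\geqslant 2$ and let $n$ be admissible. No algorithm decides whether a given $\exists\forall\exists$-sentence holds in $B(m,n)$.}

\medskip

In~\cite{Sela8}, Sela proved that free groups are stable. The next corollary shows how far the groups $B(m,n)$ are from this. By a graph we mean a nonempty set with a binary relation.

\medskip

\noindent
{\bf Corollary D.}
{\it Let $m\geqslant 2$ and let $n$ be admissible. There are fixed formulas which, for suitable values of their parameters, interpret any given finite graph in $B(m,n)$. Consequently, $\Th(B(m,n))$ has the independence property and the strict order property, and every class of groups containing $B(m,n)$ has undecidable elementary theory.}

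\medskip

Finally, finiteness of the rank is not essential.

\medskip

\noindent
{\bf Corollary E.}
{\it For admissible $n$, Theorems A and B and Corollaries C and D also hold for $B(\infty,n)$.}

\medskip

The proof of Theorem A uses the subgroup theorems of~\cite{Ivanov,IO} and Coulon's approximation of $B(m,n)$ by hyperbolic groups~\cite{Coulon}. All results that we take from these papers are stated in Section~2. The main step is to enlarge $F$ to a finite $2$-group $T$ such that $\langle T,\omega\rangle$ is infinite. We obtain $T$ by placing $F$ in a suitable infinite virtually cyclic subgroup of an approximating group and following this subgroup until it becomes finite.

Our method needs large finite $2$-subgroups, so it gives no information about odd exponents. We also do not decide whether free Burnside groups of different ranks are elementarily equivalent.

\section{Definitions and preliminaries}

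\subsection{General notation}
We set $[x,y]=xyx^{-1}y^{-1}$. Finite groups count as virtually cyclic, and all actions on metric spaces are isometric. We use the following lemma of B.\,H.~Neumann~\cite{Neumann}: a group is never a union of finitely many cosets of subgroups of infinite index.

\subsection{Finite and locally finite subgroups of free Burnside groups}
In this subsection $m\geqslant 2$, the exponent $n\geqslant 2^{48}$ is divisible by $2^9$, and $\B=B(m,n)$.

\begin{theorem}\label{thm_Iv}
{\rm (see~\cite[Theorem A]{Ivanov}, announced in~\cite{Ivanov0})}
The group $\B$ is infinite and has trivial center. Every finite subgroup of $\B$ embeds in a direct product of finite dihedral groups.
\end{theorem}

Therefore every finite subgroup $M$ of $\B$ satisfies the law
\begin{equation}\label{law}
[x^2,y^2]=1.
\end{equation}
In other words, the normal subgroup $M^2$ generated by all squares of $M$ is abelian. In particular, the Sylow $2$-subgroup of $M^2$ is normal in $M$. Since elements of odd order are squares, they also form a normal subgroup of $M$.

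\begin{theorem}\label{thm_IO}
{\rm (see~\cite{IO})}
\begin{enumerate}
\item[{\rm (a)}] The centralizer of a finite $2$-subgroup of $\B$ contains a subgroup isomorphic to $B(\infty,n)$.
\item[{\rm (b)}] The centralizer of a subgroup $H\leqslant\B$ is infinite if and only if $H$ is a locally finite $2$-group.
\item[{\rm (c)}] Every infinite locally finite subgroup of $\B$ lies in a unique maximal locally finite subgroup.
\end{enumerate}
\end{theorem}

\subsection{Hyperbolic spaces}
Let $X$ be a length space and $\delta>0$. The Gromov product is $(x,y)_z=\frac12\bigl(d(x,z)+d(y,z)-d(x,y)\bigr)$. Moving one of the three points by $\varepsilon$ changes it by at most $\varepsilon$, and $(x,y)_z+(z,y)_x=d(x,z)$. The space $X$ is {\it $\delta$-hyperbolic} if, for all $x,y,z,p\in X$,
\begin{equation}\label{four}
(x,y)_p\geqslant \min\{(x,z)_p,(z,y)_p\}-\delta.
\end{equation}
An equivalent condition is that always
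\begin{equation}\label{four2}
d(x,y)+d(z,p)\leqslant\max\{d(x,z)+d(y,p),\ d(x,p)+d(y,z)\}+2\delta.
\end{equation}
If a path from $x$ to $y$ has length at most $d(x,y)+2\delta$, then every point $z$ on it satisfies $(x,y)_z\leqslant\delta$.

A subset $Y\subseteq X$ is {\it $2\delta$-quasi-convex} if $d(x,Y)\leqslant (y,y')_x+2\delta$ for all $x\in X$ and $y,y'\in Y$. The {\it stable translation length} of an isometry $g$ is $\|g\|=\lim_{j\to\infty} d(x,g^jx)/j$. We have $\|g^j\|=|j|\,\|g\|$, and $\|g\|\leqslant d(x,gx)$ for every $x$.

The following facts are standard. We include proofs in order to fix the constants.

\begin{lemma}\label{lem_hyp}
Let $X$ be a $\delta$-hyperbolic length space.
\begin{enumerate}
\item[{\rm (a)}] Let $\mu\geqslant 0$. Suppose that points $p_0,\dots,p_N$ satisfy $d(p_{i-1},p_i)\geqslant 2\mu+4\delta$ for $1\leqslant i\leqslant N$ and $(p_{i-1},p_{i+1})_{p_i}\leqslant\mu$ for $1\leqslant i<N$. Then $d(p_0,p_N)\geqslant 2N\delta$.
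\item[{\rm (b)}] Let $g$ be an isometry, and let $(x,y)_z\leqslant\delta$ and $d(x,gx)\leqslant\varepsilon$. If $d(y,gy)\leqslant\varepsilon$ or $(y,gy)_x\geqslant d(x,z)$, then $d(z,gz)\leqslant 3\varepsilon+6\delta$.
\item[{\rm (c)}] If a finite group acts on $X$, then some point is moved by at most $10\delta$ by all its elements.
\item[{\rm (d)}] If an isometry $g$ with $\|g\|\geqslant 20\delta$ preserves a nonempty $2\delta$-quasi-convex set $Y$, then $d(x,Y)\leqslant d(x,gx)$ for all $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We show by induction that $(p_0,p_{i+1})_{p_i}\leqslant\mu+\delta$. This is clear for $i=0$. If it holds for $i-1$, then
$$(p_0,p_{i-1})_{p_i}=d(p_{i-1},p_i)-(p_0,p_i)_{p_{i-1}}\geqslant\mu+3\delta.$$
Since $(p_{i-1},p_{i+1})_{p_i}\leqslant\mu$, inequality~\eqref{four} gives the claim for $i$. It follows that $d(p_0,p_{i+1})\geqslant d(p_0,p_i)+2\delta$.

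(b) Put $\ell=d(x,z)$. Then $d(x,y)\geqslant (z,y)_x\geqslant \ell-\delta$, and hence $(gz,gy)_x\geqslant \ell-\delta-\varepsilon$. Each of the two assumptions implies $(y,gy)_x\geqslant\ell-\delta-\varepsilon$. Applying~\eqref{four} twice, we get $(z,gz)_x\geqslant \ell-3\delta-\varepsilon$. Together with $d(x,gz)\leqslant\ell+\varepsilon$, this gives the result.

(c) Fix an orbit $O$ and consider the invariant function $f(x)=\max_{y\in O}d(x,y)$. Choose $x$ with $f(x)\leqslant\inf f+\delta$. For a group element $g$, put $\ell=d(x,gx)$ and choose $z$ within $\ell/2+\delta$ of both $x$ and $gx$. By~\eqref{four2}, we have $f(z)+\ell\leqslant f(x)+\ell/2+3\delta$. Hence $\ell\leqslant 8\delta$.

(d) Choose $p\in Y$ with $d(x,p)\leqslant d(x,Y)+\delta$. For every $y\in Y$ we have $(x,y)_p=d(x,p)-(p,y)_x\leqslant 3\delta$. Thus $(x,gp)_p\leqslant 3\delta$ and $(gx,p)_{gp}\leqslant 3\delta$. Since $d(p,gp)\geqslant 20\delta$, we get $(x,p)_{gp}\geqslant 17\delta$, and~\eqref{four} gives $(x,gx)_{gp}\leqslant 4\delta$. Therefore
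$$d(x,gx)\geqslant 2d(x,p)+d(p,gp)-14\delta\geqslant d(x,Y).$$
This proves (d).
\end{proof}

Suppose that a group $G$ acts properly and cocompactly on $X$. Then $G$ is hyperbolic, and only finitely many elements move a given point by at most a given distance. Every $h\in G$ of infinite order lies in a unique maximal virtually cyclic subgroup $E(h)$. The {\it cylinder} $Y_h$ of $h$ is a certain neighborhood of the union of its quasi-axes, see~\cite[Section 2]{Coulon}. It is nonempty, $E(h)$-invariant and $2\delta$-quasi-convex.

\subsection{Approximation of free Burnside groups by hyperbolic groups}
We write $\lambda X$ for the space $X$ with its metric multiplied by $\lambda$.

\begin{definition}\label{def_cone}
(see~\cite{DG} and~\cite[Section 4]{Coulon})
The {\it cone} of radius $\rho$ over a length space $Y$ is obtained from $Y\times[0,\rho]$ by collapsing $Y\times\{0\}$ to a point, called the {\it apex}. The distance $\ell$ between $(y,\tau)$ and $(y',\tau')$ is given by
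$$
\cosh\ell=\cosh\tau\cosh\tau'-\sinh\tau\sinh\tau'\cos\Bigl(\min\Bigl\{\pi,\frac{d_Y(y,y')}{\sinh\rho}\Bigr\}\Bigr).
$$
Let $X$ be a length space with a family of subsets $Y$, each carrying its induced length metric. The {\it cone-off} $\dot X$ is the length space obtained by gluing the cone over each $Y$ to $X$ along $Y\times\{\rho\}$.
\end{definition}

The map $X\to\dot X$ is $1$-Lipschitz. Points of $X$ are at distance at least $\rho$ from all apices, and distinct apices are at distance at least $2\rho$. The closed ball of radius $\rho/4$ about an apex is the same metric space in $\dot X$ as in the cone.

The next theorem collects the properties of Coulon's construction that we need. This construction extends to even exponents the method of Delzant and Gromov~\cite{DG}.

\begin{theorem}\label{thm_C}
{\rm (see~\cite[Section 4, Proposition 5.1 and the proof of Theorem 5.4]{Coulon})}
There are positive constants $\delta,\Lambda,c,\rho$, with $\rho\geqslant 1000\delta$, such that for every $\lambda_0>0$ there is $n_1$ with the following property. Let $m\geqslant 2$ and let $n\geqslant n_1$ be divisible by $2^9$. Then there exist $\lambda\in(0,\lambda_0]$ and a sequence of epimorphisms
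$$G_0\to G_1\to G_2\to\cdots$$
with $G_0$ free of rank $m$ and with direct limit $B(m,n)$. Each $G_k$ acts properly and cocompactly on a $\delta$-hyperbolic length space $X_k$, and the following hold.
\begin{enumerate}
\item[{\rm (C1)}] Let $\Sigma\subseteq G_k$ be finite. If two points of $X_k$ at distance greater than $\Lambda$ are both moved by at most $10\delta$ by every element of $\Sigma$, then $\langle\Sigma\rangle$ is virtually cyclic.
\item[{\rm (C2)}] Every $g\in G_k$ of infinite order satisfies $\|g\|\geqslant c\lambda$ in $X_k$.
\item[{\rm (C3)}] There is a conjugation-invariant, possibly empty, set $P_k\subseteq G_k$ of elements of infinite order such that
$$G_{k+1}=G_k/K_k\quad\text{and}\quad X_{k+1}=\dot X_k/K_k.$$
Here $K_k=\langle h^n\mid h\in P_k\rangle$, and $\dot X_k$ is the cone-off of radius $\rho$ of $\lambda X_k$ over the set of cylinders $Y_h$, $h\in P_k$. The stabilizer of the apex $v_h$ of the cone over $Y_h$ is $E(h)$.
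\item[{\rm (C4)}] For $h\in P_k$, we have $\lambda\|h^n\|\geqslant 2\pi\sinh\rho$ and $K_k\cap E(h)=\langle h^n\rangle$.
\item[{\rm (C5)}] If a point of $\dot X_k$ is at distance at least $\rho/10$ from all apices, then every nontrivial element of $K_k$ moves it by at least $\rho/5$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the notation of~\cite[Proposition 5.1]{Coulon}, we have $\delta=\delta_1$ and $\lambda=C_1/\sqrt{N_1}$, where $N_1$ can be any sufficiently large integer with $N_1\leqslant n$. Properties (C1) and (C2) are the bounds on the invariant $A(G_k,X_k,\cdot)$ and on the injectivity radius that are maintained by the induction. Property (C3) describes the induction step. The inequality in (C4) is part of the small cancellation hypothesis checked in that step. The equality in (C4) and property (C5) are conclusions of the small cancellation theorem, which is also stated in~\cite[Theorem A.3]{CS}. The induction starts from the action of $G_0$ on its Cayley tree. The relevant invariants of this action do not depend on $m$, so neither does $n_1$.
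\end{remark}

\subsection{Choice of the exponent}\label{sub_choice}
With the constants of Theorem~\ref{thm_C}, we set
\begin{gather*}
a=\Lambda+\delta,\qquad D=2a+20\delta,\qquad L=2D+8\delta,\\
L'=(20\delta/c+1)L,\qquad R=8(\rho+L')+4\delta.
\end{gather*}
We apply this theorem with $\lambda_0=\delta/R$ and put $n_0=\max\{n_1,2^{48}\}$. Then
\begin{equation}\label{constants}
8L\leqslant R,\qquad \lambda R\leqslant\delta,\qquad \lambda\leqslant 1/4.
\end{equation}

\noindent
{\bf Assumption.} From now on $m\geqslant 2$, the exponent $n$ is admissible, and $\B=B(m,n)$.

\medskip

The natural maps $X_k\to X_{k+1}$ are equivariant and $\lambda$-Lipschitz. We fix a point $o\in X_0$, denote all its images by $o$, and put $|g|_k=d_{X_k}(o,go)$ for $g\in G_k$. A bar denotes the image under $G_k\to G_{k+1}$ or under $\dot X_k\to X_{k+1}$. Thus
$$|\bar g|_{k+1}\leqslant\lambda|g|_k,\qquad d(\bar x,\bar y)=\inf_{\kappa\in K_k}d(\kappa x,y)\quad (x,y\in\dot X_k).$$
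By the {\it apices of} $X_{k+1}$ we mean the images of the apices of $\dot X_k$.

\section{Proof of Theorems A and B}

We begin with three lemmas about the passage from $G_k$ to $G_{k+1}$.

\begin{lemma}\label{lem_survive}
If $g\in G_k$ is nontrivial and $|g|_k\leqslant R$, then the image of $g$ in $\B$ is nontrivial.
\end{lemma}

\begin{proof}
In $\dot X_k$, the element $g$ moves $o$ by at most $\lambda R\leqslant\delta<\rho/5$. Hence $g\notin K_k$ by (C5). So $\bar g\neq 1$ and $|\bar g|_{k+1}\leqslant R$, and we continue by induction.
\end{proof}

\begin{lemma}\label{lem_die}
Suppose that $r\in G_k$ has infinite order, $|r|_k\leqslant R$, and $\bar r\in G_{k+1}$ has finite order. Then $r\in E(h)$ for some $h\in P_k$.
\end{lemma}

\begin{proof}
By (C3), it suffices to show that $r$ fixes an apex of $\dot X_k$. Let $x\in\dot X_k$ be at distance at least $\rho/10$ from all apices. Then, for $g\in G_k$,
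\begin{equation}\label{lift}
d(x,gx)\leqslant\rho/10\quad\Longrightarrow\quad d(\bar x,\bar g\bar x)=d(x,gx).
\end{equation}
Indeed, (C5) gives $d(\kappa x,gx)\geqslant\rho/5-\rho/10$ for all nontrivial $\kappa\in K_k$.

By Lemma~\ref{lem_hyp}(c), some point $\bar p\in X_{k+1}$ is moved by at most $10\delta$ by all powers of $\bar r$. Choose a preimage $p$ of $\bar p$ and a path $\gamma$ in $\dot X_k$ from $o$ to $p$ of length at most $d(o,\bar p)+2\delta$. Every point $x$ of $\gamma$ satisfies $(o,\bar p)_{\bar x}\leqslant\delta$. Hence $d(\bar x,\bar r\bar x)\leqslant 36\delta$ by Lemma~\ref{lem_hyp}(b) with $\varepsilon=10\delta$.

Let $\gamma'$ be the part of $\gamma$ up to its first point at distance $\rho/10$ from an apex. If there is no such point, let $\gamma'=\gamma$. On $\gamma'$, the continuous function $x\mapsto d(x,rx)$ starts with a value at most $\delta$. By~\eqref{lift}, it takes no value in the nonempty interval $(36\delta,\rho/10]$. Therefore it is at most $36\delta$ on $\gamma'$.

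If $\gamma'$ ends at distance $\rho/10$ from an apex $v$, then $d(v,rv)\leqslant\rho/5+36\delta<2\rho$. Thus $rv=v$, as required.

Otherwise $\gamma'=\gamma$, and~\eqref{lift} applies at $p$. It gives $d(p,rp)\leqslant10\delta$. If $d(p,r^jp)\leqslant 10\delta$, then $d(p,r^{j+1}p)\leqslant 20\delta$, and~\eqref{lift} improves this bound to $10\delta$. So all positive powers of $r$ move $p$ by at most $10\delta$. One of them is a nontrivial element of $K_k$, which contradicts (C5).
\end{proof}

The next lemma is a special case of the description of rotations about apices in~\cite[Section 4]{Coulon}. We deduce it from the properties listed above.

\begin{lemma}\label{lem_half}
For $h\in P_k$, the only apex of $X_{k+1}$ fixed by $\bar h^{n/2}$ is $\bar v_h$.
\end{lemma}

\begin{proof}
Put $v=v_h$, and suppose that $\bar h^{n/2}$ fixes an apex $\bar v'\neq\bar v$. Since $d(\bar v,\bar v')\geqslant 2\rho$, there is a point $\bar x$ with $d(\bar v,\bar x)=\rho/4$ and $(\bar v,\bar v')_{\bar x}\leqslant\delta$. By Lemma~\ref{lem_hyp}(b), the element $\bar h^{n/2}$ moves $\bar x$ by at most $6\delta$.

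Choose a preimage $x$ of $\bar x$ with $d(v,x)=\rho/4$, and $\kappa\in K_k$ such that $g=\kappa h^{n/2}$ moves $x$ by at most $7\delta$. Then $g$ moves $v$ by less than $2\rho$, so $g\in E(h)$. By (C4), we have $\kappa\in\langle h^n\rangle$. Thus $g$ is an odd power of $h^{n/2}$, and $\lambda\|g\|\geqslant\pi\sinh\rho$. Now the formula in Definition~\ref{def_cone} gives $d(x,gx)=\rho/2>7\delta$, a contradiction.
\end{proof}

The following lemma is algebraic. It provides one finite set of conjugating elements that works for all finite subgroups simultaneously.

\begin{lemma}\label{lem_general}
Let $H\leqslant\B$ be a subgroup that is not locally finite. Let $\Omega\subseteq\B$ be a nonempty finite set such that $H\cap C(\sigma)$ has infinite index in $H$ for every $\sigma\in\Omega$. Then there is a finite set $U\subseteq H$ with the following property: for every finite subgroup $M\leqslant\B$, some $u\in U$ satisfies $u^{-1}\Omega u\cap M=\emptyset$.
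\end{lemma}

\begin{proof}
Suppose not. For a finite set $U\subseteq H$, let $\Phi_U$ be the set of maps $f\colon H\to\Omega$ such that the elements $u^{-1}f(u)u$, $u\in U$, generate a finite group. These sets are nonempty and closed in the compact space $\Omega^H$, and $\Phi_{U\cup U'}\subseteq\Phi_U\cap\Phi_{U'}$. Hence they have a common element $f$. The subgroup
$$\mathcal L_0=\langle u^{-1}f(u)u\mid u\in H\rangle$$
is locally finite and meets $u^{-1}\Omega u$ for every $u\in H$.

We claim that some finite set $Z$ meets $u^{-1}\Omega u$ for every $u\in H$. If $\mathcal L_0$ is finite, we take $Z=\mathcal L_0$. Otherwise let $\mathcal L$ be the maximal locally finite subgroup containing $\mathcal L_0$. If $g$ normalizes $\mathcal L$, then $\mathcal L\langle g\rangle$ is locally finite, so $g\in\mathcal L$. Moreover, $H\cap\mathcal L$ has infinite index in $H$, since $H$ is not locally finite. Thus $\mathcal L$ has infinitely many conjugates under $H$. Choose $|\Omega|+1$ of them, and let $Z$ be the union of their pairwise intersections. This set is finite by Theorem~\ref{thm_IO}(c). For $u\in H$, each chosen conjugate meets $u^{-1}\Omega u$. Hence two of them contain the same element of $u^{-1}\Omega u$, and the claim follows.

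So $H$ is covered by the finitely many sets $\{u\in H\mid u^{-1}\sigma u=\zeta\}$, where $\sigma\in\Omega$ and $\zeta\in Z$. Each of them is empty or a coset of $H\cap C(\sigma)$. This contradicts Neumann's lemma.
\end{proof}

The next proposition is the induction step for Theorem A.

\begin{proposition}\label{prop_main}
Let $F_0<F<S$ be finite $2$-subgroups of $\B$, where $F_0$ is normal in $S$ and has index $2$ in $F$. Suppose that $C(F_0)\cap C(\sigma)$ has infinite index in $C(F_0)$ for every $\sigma\in S\setminus F_0$. Then, for every $\omega\in S\setminus F$, there is a finite $2$-subgroup $T$ of $\B$ such that $F\leqslant T$ and $\langle T,\omega\rangle$ is infinite.
\end{proposition}

\begin{proof}
Put $\Omega=S\setminus F_0$ and fix $s\in F\setminus F_0$.

\medskip

{\it Step 1.} (Passing to an approximating group)\\
The group $C(F_0)$ is not locally finite by Theorem~\ref{thm_IO}(a). Let $U\subseteq C(F_0)$ be the finite set given by Lemma~\ref{lem_general}. After enlarging $U$, we may assume that $\langle U\rangle$ is infinite.

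Choose preimages in $G_0$ of the elements of $S$ and $U$. For large $k$, their images in $G_k$ satisfy the multiplication table of $S$ and the relations $[u,f]=1$ for $u\in U$, $f\in F_0$. Their lengths $|\cdot|_k$ tend to $0$. We fix $k$ such that these relations hold and all these lengths are at most $\delta/3$. In this way we regard $S$ as a subgroup of $G_k$ and $U$ as a subset of $G_k$. We use the same letter for an element of $G_k$ and for its images in later groups and in $\B$.

In Steps 2 and 3 we work in $G_k$ and write $|g|=|g|_k$ and $(g\,|\,g')=(go,g'o)_o$. All elements of $S$, of $U$ and of
$$\Sigma=\{u^{-1}\sigma u\mid u\in U,\ \sigma\in\Omega\}$$
have length at most $\delta$.

\medskip

{\it Step 2.} (Finding a conjugating element of bounded length)\\
We construct $y\in\langle U\rangle$ such that $D-2\delta\leqslant|y|\leqslant D+3\delta$ and
\begin{equation}\label{small}
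(y\,|\,\sigma y)\leqslant a+3\delta,\qquad (y^{-1}\,|\,\sigma y^{-1})\leqslant a+3\delta\qquad\text{for all }\sigma\in\Omega.
\end{equation}
The infinite group $\langle U\rangle$ contains arbitrarily long elements, and multiplication by an element of $U^{\pm1}$ changes the length by at most $\delta$. So there is $g\in\langle U\rangle$ with $D\leqslant|g|\leqslant D+\delta$. Put
$$\Sigma_g=\{\tau\in\Sigma\mid (g\,|\,\tau g)\geqslant a\}.$$
Choose $p\in X_k$ with $d(o,p)=a$ and $(o,go)_p\leqslant\delta$. By Lemma~\ref{lem_hyp}(b), every element of $\Sigma_g$ moves $p$ by at most $9\delta$. Since $a>\Lambda$, the group $\langle\Sigma_g\rangle$ is virtually cyclic by (C1). Hence its image in the periodic group $\B$ is finite. By the choice of $U$, there is $u_1\in U$ such that $u_1^{-1}\Omega u_1$ does not meet this image. Consequently,
$$(g\,|\,u_1^{-1}\sigma u_1g)<a\qquad\text{for all }\sigma\in\Omega.$$
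The same argument for $g^{-1}$ gives $u_2\in U$ with $(g^{-1}\,|\,u_2^{-1}\sigma u_2g^{-1})<a$ for all $\sigma\in\Omega$. We set $y=u_1gu_2^{-1}$. Then
$$(y\,|\,\sigma y)\leqslant(u_1g\,|\,\sigma u_1g)+2\delta\leqslant(g\,|\,u_1^{-1}\sigma u_1g)+3\delta,$$
and similarly for $y^{-1}=u_2g^{-1}u_1^{-1}$. This proves~\eqref{small}. The bounds on $|y|$ follow from those on $|g|$.

\medskip

{\it Step 3.} (Nontriviality of alternating words)

\medskip

{\bf Claim.} Let $N\geqslant1$ and $e_i=(-1)^{i+1}$. If $\sigma_0,\sigma_N\in S$ and $\sigma_1,\dots,\sigma_{N-1}\in\Omega$, then
$$\sigma_0y^{e_1}\sigma_1y^{e_2}\cdots\sigma_{N-1}y^{e_N}\sigma_N\neq1\quad\text{in }G_k.$$

Indeed, put $g_0=1$, $g_i=g_{i-1}\sigma_{i-1}y^{e_i}$, $p_i=g_io$ and $\mu=a+4\delta$. Then $d(p_{i-1},p_i)\geqslant D-3\delta\geqslant2\mu+4\delta$. For $1\leqslant i<N$, we get from~\eqref{small} that
$$(p_{i-1},p_{i+1})_{p_i}=(y^{e_{i+1}}\sigma_{i-1}^{-1}\,|\,\sigma_iy^{e_{i+1}})\leqslant\mu.$$
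By Lemma~\ref{lem_hyp}(a), we have $|g_N|\geqslant2\delta>|\sigma_N|$. The claim follows.

\medskip

We set
$$t=ysy^{-1},\qquad r=st,\qquad w=[(st)^2,(\omega t)^2].$$
By the claim, $r$ has infinite order in $G_k$. Furthermore,
$$w=s\,t\,s\,t\,\omega\,t\,(\omega s^{-1})\,t^{-1}s^{-1}t^{-1}\omega^{-1}t^{-1}\omega^{-1},$$
and the elements $s^{\pm1}$, $\omega^{\pm1}$, $\omega s^{-1}$ belong to $\Omega$. Substituting $t^{\pm1}=ys^{\pm1}y^{-1}$ and applying the claim, we see that $w\neq1$ in $G_k$. Both $|st|$ and $|\omega t|$ are at most $2D+8\delta=L$, so $|w|\leqslant8L\leqslant R$. By Lemma~\ref{lem_survive}, we have $w\neq1$ in $\B$. In view of the law~\eqref{law},
\begin{equation}\label{infinite}
\text{the subgroup }\langle s,t,\omega\rangle\text{ of }\B\text{ is infinite.}
\end{equation}

On the other hand, $y$ centralizes $F_0$ in $G_k$. Hence $F_0$ is normal in $\langle F,t\rangle$, and the quotient is generated by two involutions, the images of $s$ and $t$. So the subgroup $\langle F,t\rangle$ of $G_k$ is virtually cyclic.

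\medskip

{\it Step 4.} (Construction of $T$)\\
Since $r$ has finite order in $\B$, there is a last index $l\geqslant k$ such that $r$ has infinite order in $G_l$. We have $|r|_l\leqslant L\leqslant R$. By Lemma~\ref{lem_die}, there is $h\in P_l$ with $r\in E(h)$. Then $E(h)=E(r)$, and this group contains the image of $\langle F,t\rangle$ in $G_l$.

Let $M$ be the image of $E(h)$ in $\B$. It is finite and contains $F$ and $t$. Let $q\in M$ be the image of $h^{n/4}$. This element is a square in $M$ and $q^4=1$. So $q$ lies in the Sylow $2$-subgroup of $M^2$, which is normal in $M$. Therefore
$$T=\langle F,q\rangle$$
is a finite $2$-subgroup of $\B$.

\medskip

{\it Step 5.} (Checking that $\langle T,\omega\rangle$ is infinite)\\
We first bound the distance from $o$ to the apex $\bar v_h$ in $X_{l+1}$. Put $j=\lceil20\delta/(c\lambda)\rceil$. By (C2), we have $\|r^j\|\geqslant20\delta$ in $X_l$. Since $r$ preserves $Y_h$, Lemma~\ref{lem_hyp}(d) gives $d(o,Y_h)\leqslant|r^j|_l\leqslant jL$. Hence
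$$d(o,\bar v_h)\leqslant\rho+\lambda jL\leqslant\rho+L'.$$
In $G_{l+1}$, put $z=\bar h^{n/2}$ and $z'=\omega z\omega^{-1}$. Since $z$ fixes $\bar v_h$, we have $|z|_{l+1}\leqslant2(\rho+L')$. Consequently,
$$\bigl|[z,z']\bigr|_{l+1}\leqslant8(\rho+L')+4\delta=R.$$

Suppose that $\langle T,\omega\rangle$ is finite. The image of $[z,z']$ in $\B$ is $[q^2,(\omega q\omega^{-1})^2]$, which is trivial by~\eqref{law}. By Lemma~\ref{lem_survive}, the elements $z$ and $z'$ commute already in $G_{l+1}$. Thus $z'$ permutes the apices fixed by $z$, and Lemma~\ref{lem_half} shows that $z'$ fixes $\bar v_h$. By the same lemma, the only apex fixed by $z'$ is $\omega\bar v_h$. Hence $\omega\bar v_h=\bar v_h$.

By (C3), the stabilizer of $\bar v_h$ in $G_{l+1}$ is the image of $E(h)$. It follows that $\omega\in M$ in $\B$. Then $s$, $t$ and $\omega$ all lie in the finite group $M$, which contradicts~\eqref{infinite}.
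\end{proof}

\begin{proof}[Proof of Theorem A]
(a) For a finite $2$-subgroup $F$, let $\widehat F$ be the set of all $\omega\in\B$ such that $C(F)\cap C(\omega)$ has finite index in $C(F)$. This is a subgroup containing $F$. A finitely generated subgroup of $\widehat F$ centralizes a finite index subgroup of the infinite group $C(F)$. Hence it is a finite $2$-group by Theorem~\ref{thm_IO}(b). We prove that $\widehat F=F$ by induction on $|F|$.

Let $F=1$, and suppose that $\widehat F$ contains a nontrivial element. Its conjugacy class is finite and lies in $\widehat F$, so it generates a finite normal $2$-subgroup $N\neq1$ of $\B$. Let $g\in\B$ have odd order. The elements of odd order in the finite group $N\langle g\rangle$ form a normal subgroup meeting $N$ trivially, so $g$ centralizes $N$. Thus $\B/C(N)$ is a finite $2$-group. It therefore fixes a nontrivial element of $N$. This is impossible, since $\B$ has trivial center.

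Now let $F\neq1$, and suppose that $\widehat F\neq F$. Then $F$ is a proper subgroup of a finite $2$-subgroup of $\widehat F$. So there is $S\leqslant\widehat F$ containing $F$ with index $2$. A chief series of $S$ through $F$ provides a normal subgroup $F_0$ of $S$ of index $2$ in $F$. By induction $\widehat{F_0}=F_0$, and Proposition~\ref{prop_main} applies. It gives, for $\omega\in S\setminus F$, a finite $2$-subgroup $T\geqslant F$ such that $\langle T,\omega\rangle$ is infinite. The group $C(T)$ is an infinite subgroup of $C(F)$, and $\omega\in\widehat F$. Hence $C(T)\cap C(\omega)$ is infinite. By Theorem~\ref{thm_IO}(b), the finitely generated group $\langle T,\omega\rangle$ is finite, a contradiction.

\medskip

(b) Suppose that $[x^2,y^2]\neq1$. Then $\langle x,y\rangle$ is infinite by~\eqref{law}, so $C(x,y)$ is finite by Theorem~\ref{thm_IO}(b). The finite group $C(x,y,z)$ is centralized by $\langle x,y\rangle$, so it is a $2$-group by the same statement.

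Conversely, let $F$ be a finite $2$-subgroup. By Theorem~\ref{thm_IO}(a), the group $C(F)$ contains free generators $x,y$ of a copy of $B(2,n)$. We have $[x^2,y^2]\neq1$. Otherwise~\eqref{law} would be a law of $B(2,n)$, and this finitely generated periodic group would be virtually abelian, hence finite. So $C(x,y)$ is a finite group containing $F$. By (a) and Neumann's lemma, there is $z\in C(F)$ that commutes with no element of $C(x,y)\setminus F$. Then $F=C(x,y,z)$.
\end{proof}

For the proof of Theorem B we need some terminology and one more lemma.

\begin{definition}\label{def_space}
(Spaces and codes)
From now on, a {\it space} is a finite elementary abelian $2$-subgroup of $\B$, possibly trivial. We regard it as a vector space over $\mathbb F_2$, written multiplicatively. Two spaces {\it commute} if they commute elementwise. A {\it code} is a triple $(x,y,z)\in\B^3$ such that $[x^2,y^2]\neq1$ and $v^2=1$ for all $v\in C(x,y,z)$.
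\end{definition}

\begin{lemma}\label{lem_extend}
For every space $V$ and every $d\geqslant0$, there is a space $V'$ of dimension $d$ that commutes with $V$ and satisfies $V\cap V'=1$.
\end{lemma}

\begin{proof}
The $(n/2)$-th powers of the free generators of $B(\infty,n)$ are distinct involutions, as one sees in the abelianization. By Theorem~\ref{thm_IO}(a), there is therefore an involution $v\in C(V)\setminus V$. We replace $V$ by $V\times\langle v\rangle$ and repeat.
\end{proof}

We will encode linear maps by subspaces, namely by their graphs. This is a classical device, see for example Baur~\cite{Baur}.

\begin{proof}[Proof of Theorem B]
The group $\B$ has a recursive presentation, so equality of words in $\B$ is definable in arithmetic. Hence $\B$ is interpretable in $\langle\N;+,\cdot\rangle$, and $\Th(\B)$ is many-one reducible to true arithmetic. We construct a reduction in the other direction.

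\medskip

{\it Step 1.} (Quantifiers over spaces)\\
Being a code is a universal first-order property of a triple, and the condition $v\in C(x,y,z)$ is quantifier-free. By Theorem A(b), the centralizers of codes are exactly the spaces. So we may use variables for spaces in first-order formulas: a quantifier over spaces abbreviates a quantifier over codes.

\medskip

{\it Step 2.} (Quantifiers over linear maps)\\
Let $V$ and $V'$ be commuting spaces with $V\cap V'=1$. The graph $\{v\varphi(v)\mid v\in V\}$ of a linear map $\varphi\colon V\to V'$ is a space. A space $\Gamma$ is such a graph if and only if
\begin{equation}\label{graph}
\Gamma\subseteq VV',\qquad\Gamma\cap V'=1,\qquad V\subseteq\Gamma V'.
\end{equation}
The corresponding map is bijective if and only if, in addition,
\begin{equation}\label{bij}
\Gamma\cap V=1,\qquad V'\subseteq\Gamma V.
\end{equation}
Let $\Gamma_0,\Gamma_1$ be the graphs of $\varphi_0,\varphi_1$, where $\varphi_0$ is bijective. Then $\theta=\varphi_0^{-1}\varphi_1$ is an endomorphism of $V$, and for $v_1,v_2\in V$ we have
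\begin{equation}\label{theta}
\theta(v_1)=v_2\quad\Longleftrightarrow\quad\exists v'\in V'\ \bigl(v_1v'\in\Gamma_1\ \wedge\ v_2v'\in\Gamma_0\bigr).
\end{equation}
By Lemma~\ref{lem_extend}, every endomorphism of every space $V$ arises in this way. So we may also quantify over the endomorphisms of a given space.

\medskip

{\it Step 3.} (Equality, addition and divisibility of dimensions)\\
In this step $V_1,V_2,V_3$ are pairwise commuting spaces, and $d_i=\dim V_i$.

Let $\Eq(V_1,V_2)$ say that some space $W$ commutes with $V_1$ and $V_2$ and satisfies $V_1\cap W=V_2\cap W=1$ and $V_1W=V_2W$. This implies $d_1=d_2$. Conversely, suppose that $d_1=d_2$. Write $V_i=(V_1\cap V_2)\times W_i$ for $i=1,2$. The graph $W$ of an isomorphism $W_1\to W_2$ has the required properties. Thus $\Eq(V_1,V_2)$ holds if and only if $d_1=d_2$.

Let $\Add(V_1,V_2,V_3)$ say that $V_3=W_1\times W_2$ for some subspaces $W_1,W_2$ satisfying $\Eq(V_1,W_1)$ and $\Eq(V_2,W_2)$. This holds if and only if $d_1+d_2=d_3$.

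Let $\Div(V_1,V_2)$ say that $V_2$ has an endomorphism $\theta$ with the following property: every nontrivial element of $V_2$ lies in a minimal nontrivial $\theta$-invariant subspace $W$ satisfying $\Eq(V_1,W)$. We claim that this holds if and only if $d_1$ divides $d_2$. Both conditions hold when $d_2=0$, so let $d_2>0$. If $\theta$ exists, then $V_2$ is a sum of simple $\mathbb F_2[\theta]$-modules of dimension $d_1$. Hence it is a direct sum of some of them, and $d_1$ divides $d_2$. Conversely, if $d_1$ divides $d_2$, we make $V_2$ a vector space over the field with $2^{d_1}$ elements. Let $\theta$ be multiplication by a generator of the multiplicative group of this field. The minimal nontrivial $\theta$-invariant subspaces are the lines over this field, and they cover $V_2$.

\medskip

{\it Step 4.} (Translation of sentences)\\
It is well known that multiplication in $\N$ is definable from addition and divisibility, see~\cite{Rob}. Indeed, $k^2+k$ is the least common multiple of $k$ and $k+1$, and $(k+l)^2=k^2+l^2+2kl$. So it suffices to consider sentences
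$$\psi=Q_1k_1\dots Q_Nk_N\ \chi(k_1,\dots,k_N),$$
where the $Q_i$ are quantifiers and $\chi$ is a Boolean combination of formulas $k_i=k_j$, $k_i+k_j=k_l$ and $k_i\mid k_j$.

We define a sentence $\psi^*$ in the language of groups. We replace the three kinds of atomic formulas by $\Eq(V_i,V_j)$, $\Add(V_i,V_j,V_l)$ and $\Div(V_i,V_j)$, respectively. We replace $Q_ik_i$ by the same quantifier over all spaces $V_i$ that commute with $V_1,\dots,V_{i-1}$.

Let $\psi_i$ and $\psi_i^*$ be obtained by deleting the first $i$ of these quantifiers. Then, for pairwise commuting spaces $V_1,\dots,V_i$,
$$\B\models\psi_i^*(V_1,\dots,V_i)\quad\Longleftrightarrow\quad\N\models\psi_i(\dim V_1,\dots,\dim V_i).$$
For $i=N$ this is Step 3. The statement for $i$ implies the one for $i-1$, because by Lemma~\ref{lem_extend} the spaces commuting with the space $V_1\cdots V_{i-1}$ have all possible dimensions. For $i=0$ we obtain that $\psi^*$ holds in $\B$ if and only if $\psi$ holds in $\N$. The map $\psi\mapsto\psi^*$ is computable, and the proof is complete.
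\end{proof}

\section{Proofs of Corollaries}

\begin{proof}[Proof of Corollary C]
By Slobodskoi's theorem~\cite{Slob}, no algorithm decides whether a finite system
\begin{equation}\label{system}
r_1=\dots=r_p=1,\qquad w_1\neq1,\ \dots,\ w_q\neq1,
\end{equation}
where $r_i,w_j$ are group words in variables $x_1,\dots,x_k$, has a solution in some finite group. Every finite group embeds in some $\mathrm{GL}_d(\mathbb F_2)$. So it is equivalent to ask for a solution in $\mathrm{GL}_d(\mathbb F_2)$ for some $d$.

Consider the following conditions on $k+3$ triples of elements of $\B$, whose centralizers we denote by $V,V',\Gamma_0,\dots,\Gamma_k$.
\begin{enumerate}
\item[(i)] The triples are codes, the spaces $V$ and $V'$ commute, and $V\cap V'=1$.
\item[(ii)] Every $\Gamma_i$ satisfies~\eqref{graph} and~\eqref{bij}.
\end{enumerate}
Condition (i) is universal, and (ii) is an $\forall\exists$-condition. If they hold, then $\Gamma_i$ is the graph of an isomorphism $\varphi_i\colon V\to V'$, and $\theta_i=\varphi_0^{-1}\varphi_i$ belongs to $\mathrm{GL}(V)$. By~\eqref{theta}, for every word $u$ we can write an existential formula $\eta_u(v_1,v_2)$ saying that $v_1,v_2\in V$ and that $u(\theta_1,\dots,\theta_k)$ sends $v_1$ to $v_2$. We add two more conditions.
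\begin{enumerate}
\item[(iii)] $\forall v_1,v_2\ \bigl(\eta_{r_i}(v_1,v_2)\to v_1=v_2\bigr)$ for $i=1,\dots,p$.
\item[(iv)] $\exists v_1,v_2\ \bigl(\eta_{w_j}(v_1,v_2)\wedge v_1\neq v_2\bigr)$ for $j=1,\dots,q$.
\end{enumerate}
Condition (iii) is universal and (iv) is existential. Hence the existence of triples satisfying (i)--(iv) is expressed by an $\exists\forall\exists$-sentence, which can be computed from~\eqref{system}.

If this sentence holds in $\B$, then $(\theta_1,\dots,\theta_k)$ solves~\eqref{system} in the finite group $\mathrm{GL}(V)$. Conversely, suppose that~\eqref{system} has a solution $(\theta_1,\dots,\theta_k)$ in $\mathrm{GL}_d(\mathbb F_2)$. By Lemma~\ref{lem_extend}, there are commuting spaces $V,V'$ of dimension $d$ with $V\cap V'=1$. We identify $\mathrm{GL}(V)$ with $\mathrm{GL}_d(\mathbb F_2)$, choose an isomorphism $\varphi_0\colon V\to V'$, and put $\varphi_i=\varphi_0\theta_i$. By Theorem A(b), the spaces $V,V'$ and the graphs of the $\varphi_i$ have codes. These codes satisfy (i)--(iv).
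\end{proof}

\begin{proof}[Proof of Corollary D]
The parameters are five codes that describe a space $V$ and two endomorphisms $\theta_1,\theta_2$ of $V$, as in Step 2 of the proof of Theorem B. The vertices of the graph are the minimal nontrivial $\theta_1$-invariant subspaces of $V$. They are represented by codes, two codes being equivalent if they have the same centralizer. There is an edge from $W$ to $W'$ if every $\theta_1$-invariant subspace containing $\theta_2(W)$ contains $W'$. All these conditions are given by fixed first-order formulas.

Let $\mathcal E$ be a binary relation on $\{1,\dots,k\}$. Take $V=W_1\times\dots\times W_k$ with $\dim W_i=i$. We identify $W_i$ with the additive group of the field of order $2^i$, and let $\theta_1$ act on it as multiplication by a generator of the multiplicative group. The $W_i$ are pairwise non-isomorphic simple $\mathbb F_2[\theta_1]$-modules. So the invariant subspaces of $V$ are exactly the products of some of the $W_i$. Choose $\theta_2$ whose component $W_i\to W_j$ is nontrivial if and only if $(i,j)\in\mathcal E$. The resulting graph is isomorphic to $(\{1,\dots,k\},\mathcal E)$.

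Taking all finite bipartite graphs gives the independence property. Taking all finite linear orders gives the strict order property.

For the last assertion we use the usual interpretation method. In the language of one binary relation, no recursive set contains all logically valid sentences while containing no sentence that fails in a finite structure, see~\cite{ELTT}. For a sentence $\psi$ in this language, let $\psi^\circ$ say that, whenever a tuple of parameters defines a graph by the formulas above, this graph satisfies $\psi$. If $\psi$ is valid, then $\psi^\circ$ holds in all groups. If $\psi$ fails in a finite graph, then $\psi^\circ$ fails in $\B$. Hence no class of groups containing $\B$ has a decidable theory.
\end{proof}

\begin{proof}[Proof of Corollary E]
The group $B(\infty,n)$ is the increasing union of its retracts $B(m,n)$. Therefore the law~\eqref{law} for finite subgroups, Theorem~\ref{thm_IO}(a) and Theorem A(a) hold for it. It also embeds in $B(2,n)$ by Theorem~\ref{thm_IO}(a). Hence each of its subgroups with infinite centralizer is a locally finite $2$-group. Finally, it has a recursive presentation. These are the only properties of $\B$ used in the proofs of Theorem A(b), Theorem B and Corollaries C and D.
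\end{proof}

\def\refname{REFERENCES}
\begin{thebibliography}{99}

\bibitem{Adian} S.\,I. Adian, {\it The Burnside problem and identities in groups}, Ergeb. Math. Grenzgeb. {\bf 95}, Springer, Berlin, 1979.

\bibitem{Baur} W. Baur, {\it Decidability and undecidability of theories of abelian groups with predicates for subgroups}, Compositio Math. {\bf 31} (1975), 23--30.

\bibitem{Coulon} R. Coulon, {\it Infinite periodic groups of even exponents}, arXiv:1810.08372.

\bibitem{CS} R. Coulon, Z. Sela, {\it Equations in Burnside groups}, arXiv:2112.07409.

\bibitem{DG} T. Delzant, M. Gromov, {\it Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. {\bf 1} (2008), 804--836.

\bibitem{ELTT} Yu.\,L. Ershov, I.\,A. Lavrov, A.\,D. Taimanov, M.\,A. Taitslin, {\it Elementary theories}, Russian Math. Surveys {\bf 20} (1965), no.~4, 35--105.

\bibitem{Ivanov0} S.\,V. Ivanov, {\it On the Burnside problem on periodic groups}, Bull. Amer. Math. Soc. {\bf 27} (1992), 257--260.

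\bibitem{Ivanov} S.\,V. Ivanov, {\it The free Burnside groups of sufficiently large exponents}, Internat. J. Algebra Comput. {\bf 4} (1994), 1--308.

\bibitem{IO} S.\,V. Ivanov, A.\,Yu. Ol'shanskii, {\it On finite and locally finite subgroups of free Burnside groups of large even exponents}, J. Algebra {\bf 195} (1997), 241--284.

\bibitem{KM} O. Kharlampovich, A. Myasnikov, {\it Elementary theory of free non-abelian groups}, J. Algebra {\bf 302} (2006), 451--552.

\bibitem{Lysenok} I.\,G. Lysenok, {\it Infinite Burnside groups of even exponent}, Izv. Math. {\bf 60} (1996), 453--654.

\bibitem{Mal1} A.\,I. Mal'cev, {\it On a correspondence between rings and groups}, Mat. Sb. {\bf 50} (1960), 257--266.

\bibitem{Mal2} A.\,I. Mal'cev, {\it On free solvable groups}, Dokl. Akad. Nauk SSSR {\bf 130} (1960), 495--498.

\bibitem{Neumann} B.\,H. Neumann, {\it Groups covered by permutable subsets}, J. London Math. Soc. {\bf 29} (1954), 236--248.

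\bibitem{NA} P.\,S. Novikov, S.\,I. Adian, {\it Infinite periodic groups I, II, III}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 32} (1968), 212--244, 251--524, 709--731.

\bibitem{Rob} J. Robinson, {\it Definability and decision problems in arithmetic}, J. Symbolic Logic {\bf 14} (1949), 98--114.

\bibitem{Sela6} Z. Sela, {\it Diophantine geometry over groups VI: the elementary theory of a free group}, Geom. Funct. Anal. {\bf 16} (2006), 707--730.

\bibitem{Sela8} Z. Sela, {\it Diophantine geometry over groups VIII: stability}, Ann. of Math. {\bf 177} (2013), 787--868.

\bibitem{Slob} A.\,M. Slobodskoi, {\it Undecidability of the universal theory of finite groups}, Algebra and Logic {\bf 20} (1981), 139--156.

\bibitem{Zam} A.\,P. Zamyatin, {\it A non-abelian variety of groups has an undecidable elementary theory}, Algebra and Logic {\bf 17} (1978), 13--17.

\end{thebibliography}

\end{document}
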